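# Global Persistence of the Peregrine Rogue Wave Under Non-Integrable Perturbations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Peregrine soliton is an exact rogue wave of the cubic nonlinear Schrödinger equation. Evidence that it survives the loss of integrability has come from formal expansions and from computations on bounded space-time boxes. We prove persistence on the entire $(x,t)$-plane. The result covers an open class of nonlinearities, including $|\psi|^{2p}\psi$ for every $p$ near $1$, and allows third-order dispersion when a weak fourth-order term is also present. The perturbed equation has an exact solution that stays close to the Peregrine soliton for all times, up to a slowly varying phase. Its modulus returns to the background, locally uniformly, as $t\to\pm\infty$. The proof controls the radiation through its momentum flux and requires no spectral or numerical hypothesis.

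## I. Introduction: Motivation & Approach

Rogue waves are large, short-lived peaks on an otherwise regular wave train. Their standard model is the Peregrine soliton (PS) of the nonlinear Schrödinger (NLS) equation [1], which has been observed in optical fibers [2] and water tanks [3]. Its formula relies on integrability, which these media possess only approximately.

Several works have therefore examined perturbed equations. Ankiewicz, Devine and Akhmediev [4] found first-order corrections to the PS. Ward, Kevrekidis and Whitaker [5] treated time as a second spatial variable and continued the PS numerically on the periodic box $[-5,5]^2$, varying the power of the nonlinearity and the third-order dispersion (TOD). They found that the peak survives while the background develops ripples. The method was later applied to a nonlocal model [6], and radiation from perturbed Peregrine waves is discussed in [7].

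The rigorous results closest to this question are of a different kind. Schneider and Thorin [8] justify Peregrine dynamics in nonlinear wave equations on bounded intervals of the slow time. Henninger [9] constructs space-time localized solutions of wave equations with variable coefficients. We know of no result giving exact solutions that stay near the PS for all times, for an open set of nonlinearities. The PS is unstable [10], and continuous dependence under a perturbation of size $\delta$ reaches only times of order $\log(1/\delta)$.

Here we obtain such a result. We keep the space-time viewpoint of [5] but remove the box. The unstable long waves satisfy an *elliptic* equation in $(x,t)$, so they are determined by the nonlinear terms. The shorter waves carry a *positive momentum flux* across each line $x=\mathrm{const}$, and conservation of momentum keeps them small at every distance. Integrability enters only through the linearization at the unperturbed PS.

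Controlling tails by a conserved quantity is an idea from the theory of generalized breathers [11,12]. There periodicity supplies a spectral gap and a center manifold, whereas our problem has no gap. We also use Kato's smoothing multiplier [13] and a separation of the phase familiar from the Gross–Pitaevskii equation [14]. Solutions of the linearized equation at the PS were constructed in [15], and Bäcklund transformations were used to prove nondegeneracy of the KP-I lump in [16].

Section II states the results, Sec. III discusses their limits, and Sec. IV contains the proof.

## II. Implementation: Model & Results

Our main example is

$$
i\psi_t+\tfrac12\psi_{xx}+|\psi|^{2p}\psi-i\epsilon\psi_{xxx}-\beta\psi_{xxxx}=0, \tag{1}
$$

which is the model of [5] when $\beta=0$. More generally, with $D=-i\partial_x$, consider

$$
\mathcal F(u):=iu_t-\Omega(D)u+(|u|^2-1)u+g(u)=0,\qquad \Omega(k)=\tfrac12k^2+\epsilon k^3+\beta k^4. \tag{2}
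$$

Here $g(u)=\gamma(|u|^2)u$ is $C^2$ on $\mathbb C\simeq\mathbb R^2$, and $\gamma$ is real. We require $\gamma(1)=\gamma'(1)=0$, which only normalizes the frequency and length scales. The perturbation has *size at most $\delta$* if

$$
|\nabla^2g(u)|\le\delta(1+|u|)^3,\qquad |\epsilon|\le\delta,\qquad \epsilon^2\le\beta\le\delta. \tag{3}
$$

The case $\epsilon=\beta=0$ is included. For $\delta=0$ the PS is

$$
P=1-\frac{4(1+2it)}{F},\qquad F=1+4x^2+4t^2 .
$$

**Theorem.** *There are $\delta_0,C>0$ with the following property. If (3) holds with $0<\delta\le\delta_0$, then (2) has a continuous distributional solution on $\mathbb R^2$ of the form*

$$
u=e^{i\phi}P+z,
$$

*with $\phi$ real and smooth, such that:*

*(a) $|z(x,t)|\le C\delta\sqrt{\log(2+|x|)}$ and $|\nabla_{x,t}\phi|\le C\delta$ everywhere.*

*(b) For every interval $I$ of length one,*

$$
\int_{\mathbb R}\!\int_I\big(|z|^2+|z_x|^2+|\nabla\phi|^2\big)\,dx\,dt+\sup_t\|z(\cdot,t)\|^2_{H^{1/2}(I)}\le C\delta^2 .
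$$

*(c) $z$ and $\nabla\phi$ tend to zero as $t\to\pm\infty$, uniformly for $x$ in bounded sets.*

Thus $|u|$ rises from $1$ to the height $|u(0,0)|=3+O(\delta)$ and returns to $1$. By (b), the error is $O(\delta)$ in $L^q(I)$ for each $q<\infty$, at every instant and however distant $I$ is. Modulational instability therefore never develops elsewhere. The wave is also localized in all directions in mean square: the average of $(|u|-1)^2$ over a disc of radius $\varrho\ge1$ is $O(\varrho^{-2}+\delta^2\varrho^{-1})$.

**Corollary.** *Let $\epsilon^2\le\beta$, and let $\delta=|p-1|+|\epsilon|+\beta$ be sufficiently small. Then (1) has a global solution $\psi=e^{it}u(\sqrt p\,x,pt)$ with $u$ as in the Theorem. In particular, the PS persists for the pure power NLS for every $p$ near $1$.*

*Proof.* The substitution gives (2) with coefficients $\epsilon\sqrt p$ and $\beta p$, and with $\gamma(s)=(s^p-1)/p-(s-1)$. For $|p-1|\le1/4$,

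$$
|\partial_p\nabla^2g|\le C|u|^{2p-1}\big(1+|\log|u||\big)\le C(1+|u|)^3 .
$$

Since $g=0$ at $p=1$, condition (3) holds with $C\delta$ in place of $\delta$. ∎

The same rescaling covers weakly cubic-quintic and weakly saturable nonlinearities. The restriction $\epsilon^2\le\beta$ makes the flux symbol $k\Omega'(k)=k^2(1+3\epsilon k+4\beta k^2)$ positive for $k\neq0$.

## III. Conclusions & Future Work

For small changes of the nonlinearity, the persistence observed numerically in [5] holds as a theorem on the whole plane. It also holds under combined third- and fourth-order dispersion satisfying (3).

Two settings computed in [5] are not covered. One is TOD with $\beta=0$, where the flux changes sign at large wavenumber. The other is the cnoidal background. In addition, $\delta_0$ comes from a compactness argument and is not explicit. We do not prove uniqueness, convergence of the phase $\phi$, or pointwise decay of $z$ as $|x|\to\infty$. These are natural questions for further work.

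## IV. Supplementary Information

### A. Methods

Write $r=(x^2+t^2)^{1/2}$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. Adjoints refer to the pairing $\langle f,y\rangle=\operatorname{Re}\iint f\bar y$. Fix an even smooth cutoff $\chi$, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$.

A function is *symmetric* if it equals $U^\star(x,t)=\bar U(-x,-t)$. Both (2) and $P$ have this symmetry. A function is *located at* $l\in\mathbb Z$ if it is supported in $|x-l|\le C$. Constants are independent of $\delta,\epsilon,\beta,g$ and of all indices.

**Separating the phase.** For a large constant $R$, set

$$
\Theta=(1-\chi(r/R))\operatorname{Im}P,\qquad P=e^{i\Theta}(1+w_0).
$$

Let $C_0$ denote constants independent of $R$. Since $P=1+i\operatorname{Im}P+O(r^{-2})$, for each multi-index $\alpha$ we have

$$
|w_0|\le C_0\langle r\rangle^{-1},\qquad |\partial^\alpha\nabla\Theta|\le C_0(R+r)^{-2},\qquad |\partial^\alpha w_0|\le C\langle r\rangle^{-2}. \tag{4}
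$$

Let $\Pi=\Pi^x\Pi^t$ be a product of even, nonnegative, compactly supported mollifiers, so wide that $\Pi|w_0|\le\frac14$ for all $R$. We fix $\Pi$ first, then $R$, then $\delta_0$.

For a complex $w$ and a real $\phi$, put

$$
E=e^{-i\phi}\mathcal F\big(e^{i\phi}(1+w)\big),\qquad Z=(w,w_1,w_2,\phi_t,\phi_x,\phi_{xx}),
$$

where $w_1=w_x$ and $w_2=\sqrt\beta\,w_{xx}$. Choose $H$ with $\nabla H(u)=(|u|^2-1)u+g(u)$. The Lagrangian density is $\frac12\operatorname{Re}(iw_t\bar w)+\ell(Z)$, with

$$
\ell=-\tfrac12\phi_t(|1+w|^2-1)-\tfrac14|y_1|^2+\frac{\epsilon}{2\sqrt\beta}\operatorname{Re}(iy_2\bar y_1)-\tfrac12|y_2|^2+H(1+w),
$$

$$
y_1=w_1+i\phi_x(1+w),\qquad y_2=w_2+\sqrt\beta\big(2i\phi_xw_1+(i\phi_{xx}-\phi_x^2)(1+w)\big).
$$

Terms containing $y_2$ are omitted if $\beta=0$. The variational derivatives in $w$ and $\phi$ are $E$ and $\operatorname{Im}((1+\bar w)E)$. Let $W(Z)$ be $\ell$ minus its second-order Taylor polynomial at $0$.

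Our unknown is a single function $U=a+ib$, taken modulo imaginary constants. It determines

$$
\phi=\Pi b,\qquad w=U-i\phi,\qquad BU:=Z .
$$

The adjoint of $B$ is the sum of a local part $\Xi'=\Xi_1-\partial_x\Xi_2+\sqrt\beta\,\partial_x^2\Xi_3$ and a mollified part:

$$
B^*\Xi=\Xi'-i\Pi\big(\operatorname{Im}\Xi'+\partial_t\Xi_4+\partial_x\Xi_5-\partial_x^2\Xi_6\big).
$$

Vary the action at an arbitrary smooth pair $(w,\phi)$, in the directions determined by test functions $U$. This gives

$$
E+i\Pi\operatorname{Im}(\bar wE)=L(w+i\phi)+B^*W'(Z),\qquad LU:=iU_t-\Omega(D)U+2\operatorname{Re}U. \tag{5}
$$

We seek $u=e^{i(\Theta+\phi)}(1+w_0+w)$. Let $Z_0$ correspond to $(w_0,\Theta)$. The right side of (5) vanishes at $(w_0+w,\Theta+\phi)$ exactly when

$$
(L+V)U+f_*+B^*M(BU)+B^*W'(BU)=0. \tag{6}
$$

Here

$$
V=B^*W''(Z_0)B,\qquad M(Z)=W'(Z_0+Z)-W'(Z_0)-W''(Z_0)Z-W'(Z),
$$

$$
f_*=Te^{-i\Theta}\mathcal F(P),\qquad TE=E+i\Pi\operatorname{Im}(\bar w_0E).
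$$

Since $|P|-1=O(r^{-2})$, we have $|f_*|+|\partial_xf_*|\le C\delta\langle r\rangle^{-4}$.

**Norms.** Let $I_j=[j,j+1]$, let $\|\cdot\|_{q,j}$ be the norm of $L^q(I_j\times\mathbb R)$, and let $\|\cdot\|_{\rm ul}=\sup_j\|\cdot\|_{2,j}$. Set

$$
[U]_j=\|BU\|_{2,j}+\|w\|_{10,j},\qquad \|U\|_X=\sup_j[U]_j .
$$

A *source* is a distribution $f=f^{(0)}+\sqrt\beta\,\partial_xf^{(1)}$, represented by the pair $\vec f=(f^{(0)},f^{(1)})$. Taking infima over representations, set

$$
\|f\|_*=\inf\|\vec f\|_{\rm ul},\qquad \|f\|_Y=\inf\sum_j\big(\|\vec f\|_{1,j}+\|\vec f\|_{2,j}\big).
$$

The resulting spaces $X,Y$ are Banach spaces. The space $Y$ for $\beta=0$ is denoted $Y^0$, and it embeds in every $Y$.

**Lemma 1.** *Let $\rho=\|U\|_X\le C$, and let $\theta$ be located at $l$, smooth and bounded with its derivatives. Then $\|\theta W(BU)\|_{L^1}\le C\rho^3$ and $\|\theta W'(BU)\|_{L^1}\le C\rho^2$. The first three components of $\theta W'(BU)$ are also $O(\rho^2)$ in $L^2$. Moreover, with representations located at $l$,*

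$$
\begin{aligned}
\|B^*\theta W'(BU)\|_Y&\le C\rho^2,\\
\|B^*\theta W''(Z_0)BU\|_Y&\le C\langle l\rangle^{-3/2}\textstyle\sum_{|j-l|\le C}[U]_j,\\
\|B^*\theta M(BU)\|_Y&\le C\min(\rho^2,\langle l\rangle^{-3/2}\rho).
\end{aligned}
$$

*Proof.* Since $\phi=\Pi\operatorname{Im}w+\Pi\phi$, every derivative of $\phi$ of positive order is bounded in $L^2\cap L^\infty$ on a strip by the neighboring $[U]_j$.

Apart from the contribution of $H$, the function $W$ is a polynomial with bounded coefficients whose terms have degree at least three. Each term has at most two factors among $w,w_1,w_2$. Up to conjugation, the possible pairs are

$$
ww,\quad ww_1,\quad ww_2,\quad \sqrt\beta\,w_1w_1,\quad \sqrt\beta\,w_1w_2 .
$$

Hence $\partial_xW_{w_2}$ involves no derivatives of $w$ beyond $w_1,w_2$, and we place $\partial_x(\theta W_{w_2})$ in $f^{(1)}$. The terms of $W_{w_1}$ containing $w_1$ or $w_2$ carry a factor $\sqrt\beta$ and also go into $f^{(1)}$. Its other terms can be differentiated and go into $f^{(0)}$. Every resulting local term is at least quadratic and has at most one factor among $w,w_1,w_2$, so it lies in $L^1\cap L^2$. For the mollified part, $L^1$ bounds on $W'$ suffice.

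Each polynomial term of $W''(Z_0)Z$ or $M(Z)$ has a factor from $Z_0$. By (4), that factor and its derivatives are $O(\langle l\rangle^{-3/2})$ in $L^2\cap L^\infty$ near $l$. Each term of $M$ also has at least two factors from $Z$.

Finally, $H$ contributes $\Gamma(w)=\nabla H(1+w)-2\operatorname{Re}w$ to $W'$. It satisfies $\Gamma(0)=\Gamma'(0)=0$ and $|\Gamma''|\le C\langle w\rangle^3$. Its contribution to $M$ is therefore at most $C|w|\langle w\rangle^3\min(|w|,|w_0|)$. The bounds follow from $w\in L^2\cap L^{10}$. ∎

### B. Linear estimates on the background

No constant in this subsection depends on $R$.

**Lemma 2.** *(i) Let $(i\partial_t-\Omega(D))y=f$ and $s\ge0$. Suppose that $y,y_x,\sqrt\beta y_{xx},\vec f$ have norm at most $A$ in $L^2(\mathbb R;H^s(j-1,j+2))$. Then $y$ has norm at most $CA$ in $C_0(\mathbb R;H^{s+1/2}(I_j))$ and in $L^{10}(I_j\times\mathbb R)$. Here $C_0(\mathbb R;\cdot)$ denotes continuous functions vanishing as $t\to\pm\infty$.*

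*(ii) If $LU=f$, then*

$$
[U]_j+\|w\|_{L^\infty H^{1/2}(I_j)}+\|w_t\|_{L^2H^{-2}(I_j)}\le C\sum_{|i-j|\le C}\|(a,U_x,\sqrt\beta U_{xx},\vec f)\|_{2,i}.
$$

*Proof.* (i) Multiply $y$ by a cutoff in $x$. Since $|\epsilon|\le\sqrt\beta$, the commutator is a source obeying the same bound, so we may assume compact support in $x$. Then

$$
\Big|\frac d{dt}\|y\|^2_{H^{s+1/2}}\Big|\le C\|\vec f\|_{H^s}\|(y,y_x,\sqrt\beta y_{xx})\|_{H^s},
$$

as is justified by mollification. Both the right side and $\|y\|^2_{H^{s+1/2}}$ are integrable in $t$. This proves the first claim, and $H^{1/2}\subset L^{10}$ gives the second.

(ii) The equation bounds $\Pi^xb_t$ in $L^2$. Together with $b_x$, this bounds $\nabla\phi$, its derivatives, and $b-\Pi b=(1-\Pi^x)b+(1-\Pi^t)\Pi^xb$. The remaining bounds follow from (i) and

$$
(i\partial_t-\Omega(D))w=f-2a+\phi_t+i\Omega(D)\phi .\qquad∎
$$

**The momentum flux.** For a large constant $\Lambda$, define

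$$
\mu_j=\Big\langle\frac{x-j}{\Lambda}\Big\rangle^{-4},\qquad \zeta_j=\int_x^\infty\mu_j,\qquad N_j(y)^2=\iint\mu_j\big(|y|^2+|y_x|^2+\beta|y_{xx}|^2\big).
$$

The skew operator $\mathcal A_j=\zeta_j\partial_x+\frac12\zeta_j'$ commutes with $i\partial_t$ and with $\operatorname{Re}$. For Schwartz $y$, integration by parts gives $\langle Ly,\mathcal A_jy\rangle=Q_j(y)$, where

$$
\begin{aligned}
Q_j(y)={}&\tfrac12\iint\mu_j\big(|y_x|^2-3\epsilon\operatorname{Re}(iy_{xx}\bar y_x)+4\beta|y_{xx}|^2\big)\\
&-\tfrac18\iint\mu_j''|y|^2-\tfrac\epsilon2\langle iy_{xx},\mu_j'y\rangle+\beta\langle y_{xx},2\mu_j'y_x+\tfrac12\mu_j''y\rangle .
\end{aligned}
$$

The first line is positive definite in $(y_x,\sqrt\beta y_{xx})$, because $\epsilon^2\le\beta$ and $9<16$. The second line is $O(\Lambda^{-1}N_j^2)$. For large $\Lambda$, therefore,

$$
cN_j(y)^2-C\iint\mu_j|y|^2\le Q_j(y)\le CN_j(y)^2. \tag{7}
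$$

Suppose the spatial spectrum of $y$ lies in $|k|\ge\frac12$. Then $y$ is the convolution of $y_x$ with a bounded, rapidly decreasing kernel. Hence $\iint\mu_j|y|^2\le C\iint\mu_j|y_x|^2$ uniformly in $\Lambda\geq 1$. We fix $\Lambda$ so large that $Q_j(y)\ge cN_j(y)^2$ for all such $y$.

The weight $\zeta_j-\zeta_0$ is $O(|x|^{-3})$ at both ends. By mollification,

$$
\langle Ly,(\mathcal A_j-\mathcal A_0)y\rangle=Q_j(y)-Q_0(y) \tag{8}
$$

whenever $\sup_iN_i(y)+\|Ly\|_*<\infty$. The same identity holds with $i\partial_t-\Omega(D)$ in place of $L$.

For long waves we use the norm $\|U\|_\flat=\sum_{n\le4}\|\partial_x^n(a,U_x,U_t)\|_{\rm ul}$.

**Lemma 3.** *There are uniformly bounded, translation-invariant operators $G_\pm=G^\flat+G^\sharp_\pm:Y\to X$ with $LG_\pm=I$, with $G_\pm L=I$ on $C_c^\infty$, and with $(G_+f)^\star=G_-f^\star$. They have the following properties.*

*(i) $LG^\flat f=\chi(D)f$ and $\|G^\flat f\|_\flat\le C\|f\|_Y$. For a finite sum of sources $f_l=B^*\Xi_l$, with $\vec f_l$ and $\Xi_l$ located at $l$,*

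$$
\Big\|G^\flat\sum_lf_l\Big\|_\flat\le C\sup_l\big(\|\vec f_l\|_{L^2}+\|\Xi_l\|_{L^1}\big).
$$

*(ii) $G^\sharp_\pm f$ has spectrum in $|k|\ge\frac12$. If $\vec f$ is located at $l$, then $N_j(G^\sharp_\pm f)\le C\|\vec f\|_{L^2}$. When $\pm(l-j)\ge0$, this bound gains a factor $\langle l-j\rangle^{-3/2}$.*

*Proof.* Use Fourier variables $(k,\tau)$, and put $\Omega_e=\frac12k^2+\beta k^4$ and $\tau'=\tau+\epsilon k^3$. Acting on real and imaginary parts, the inverse symbol of $L$ is

$$
\frac1{\tau'^2+\Omega_e(2-\Omega_e)}\begin{pmatrix}\Omega_e&-i\tau'\\ i\tau'&\Omega_e-2\end{pmatrix}.
$$

For $|k|\le1$ the denominator is comparable to $k^2+\tau^2$. Multiplying by $\chi(k)$ defines $(a,\nabla U)$ for $U=G^\flat f$, and hence $U$ modulo imaginary constants.

Split the symbols of $(a,\nabla U)$ and their $x$-derivatives using $\chi(\tau)$. The parts away from the origin have bounded $k$-derivatives of every order. By Plancherel's theorem in $t$, they map $L^2$ on strip $l$ to $L^2$ on strip $j$ with norm rapidly decreasing in $|j-l|$.

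The parts near the origin have a singularity of order $-1$, so their kernels are $O(\langle r\rangle^{-1})$. These kernels have finite ul-norm, which proves the first bound. If $f=B^*\Xi$, the symbol giving $\operatorname{Im}f$ vanishes at the origin. Only the second column of the matrix produced order $-1$, so the order improves to $0$ and the kernels are $O(\langle r\rangle^{-2})$. Their $L^2$ norms on strips are $O(\langle j-l\rangle^{-3/2})$, which is summable. This proves (i).

For (ii), take $\vec f\in C_c^\infty$ located at $l$ and a small $\nu>0$. The symbol of $L+\nu\partial_x$ is a Hermitian matrix plus $i\nu k$. Thus $y=(L+\nu\partial_x)^{-1}(1-\chi(D))f$ is a Schwartz function. Pairing its equation with $\mathcal A_jy$ gives

$$
Q_j(y)+\nu\iint\zeta_j|y_x|^2+\frac\nu4\iint\mu_j'|y|^2=\langle(1-\chi(D))f,\mathcal A_jy\rangle .
$$

The kernel of $\chi(D)$ decreases rapidly, and $\zeta_j(x)\le C\langle x-l\rangle^3\zeta_j(l)$. Therefore

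$$
N_j(y)^2\le C\zeta_j(l)\,\|\vec f\|_{L^2}\sup_iN_i(y).
$$

Taking the supremum over $j$ gives the first bound. The gain for $l\ge j$ follows from $\zeta_j(l)\le C\langle l-j\rangle^{-3}$.

Extend to $Y$ by density and summation. Since $Y$ is separable, these operators converge weakly along a sequence $\nu\to0$. Call the limit $G_+^\sharp$, and define $G_-^\sharp$ by conjugation with $\star$. The uniform bounds make the $\nu$-terms vanish in both inverse identities. Boundedness into $X$ follows from Lemma 2. ∎

**Lemma 4.** *Let $U=G_+f_++G_-f_-$ with $f_\pm\in Y$. Put $f=f_++f_-$, $U^\flat=G^\flat f$ and $U^\sharp=U-U^\flat$. Then*

$$
\|U\|_X^2\le C\Big(N_0(U^\sharp)^2+\|U^\flat\|_\flat^2+\|f\|_*^2+\sup_j|\langle f,(\zeta_j-\zeta_0)U_x\rangle|\Big).
$$

*Proof.* Let $\zeta=\zeta_j-\zeta_0$ and $N=\sup_iN_i(U^\sharp)$. Expand $\langle LU,\zeta U_x\rangle$, mollifying first to justify the integrations by parts.

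By (8), the term containing $U^\sharp$ twice is $Q_j(U^\sharp)-Q_0(U^\sharp)+O(\|f\|_*N)$. The two mixed terms sum to

$$
\langle U^\sharp,[L,\zeta]U^\flat_x-\zeta'LU^\flat\rangle=O(N\|U^\flat\|_\flat).
$$

Writing $U^\flat=a+ib$, the last term is

$$
\iint\zeta'\big(ab_t-a^2-\tfrac14|U^\flat_x|^2-\tfrac\beta2|U^\flat_{xx}|^2\big)+\langle i\epsilon U^\flat_{xx}+\beta U^\flat_{xxx},\zeta'U^\flat_x\rangle=O(\|U^\flat\|_\flat^2).
$$

Use $Q_j(U^\sharp)\ge cN_j(U^\sharp)^2$, take the supremum over $j$, and apply Lemma 2. ∎

### C. The linearization at the Peregrine soliton

Let $G=\frac12(G_++G_-)$. This operator commutes with $\star$.

**Proposition 5.** *For $R$ large and $\delta$ small, $I+VG$ is invertible on the symmetric part of $Y$, with uniformly bounded inverse.*

*Proof. Step 1: small and compact parts.* Write $V=S+K$, where

$$
SU=e^{-i\Theta}(i\partial_t-\Omega(D))(e^{i\Theta}w)-(i\partial_t-\Omega(D))w .
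$$

By (4), $\|S\|_{X\to Y}\le C_0\sum_l(R+|l|)^{-3/2}$. Choose $R$ so that $\|SG\|\le\frac12$.

The remainder $KU$ consists of $\Gamma'(w_0)w$, derivatives of $\phi$ multiplied by smooth $O(r^{-2})$ coefficients, and mollified terms with such coefficients. The set of all $KGf$ with $\|f\|_Y\le1$, for all admissible parameters together, is precompact in $Y^0$. Indeed, its tails are uniformly small, and local compactness follows from Lemma 2 and the Aubin–Lions lemma. In particular, $I+VG$ is Fredholm of index zero.

*Step 2: a limiting obstruction.* Suppose the proposition fails. Then there are parameters with $\delta_n\to0$, and symmetric functionals $v_n\in Y^*$ of norm one, such that $\|(I+VG)^*v_n\|\to0$. Along a subsequence, $v_n\to v_\infty$ weak-$*$ on $Y^0$. The limit is a uniformly locally $L^2$ function. We will show that $v_\infty=0$. Step 1 then gives $\|(KG)^*v_n\|\to0$, and hence the contradiction $1\le\frac12+o(1)$.

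Let $L^0,V^0$ be the unperturbed operators. Along a further subsequence, $G$ converges weakly on $Y^0$ to a translation-invariant operator $G^0$, with $L^0G^0=G^0L^0=I$ on $C_c^\infty$. For $f\in C_c^\infty$, translation invariance bounds all derivatives of $BGf$ in the ul-norm. They therefore converge locally uniformly, and (4) gives $VGf\to V^0G^0f$ in $Y^0$. Thus

$$
\langle v_\infty,(L^0+V^0)U\rangle=0 \tag{9}
$$

for $U\in G^0C_c^\infty$, and in particular for $U\in C_c^\infty$.

Let $\mathcal D$ consist of the smooth $U'$ with $\|\langle r\rangle\partial^\alpha U'\|_{\rm ul}<\infty$ for all $\alpha$. Identity (9) extends to $U=G^0f+U'$ with $U'\in\mathcal D$, provided $(L^0+V^0)U\in Y^0$. To see this, note that $L^0U'\in Y^0$ and that $\chi(r/n)U'\to U'$ in $X$. The commutator $[L^0,\chi(r/n)]U'$ has $L^1\cap L^2$ norm $O(n^{-3/2})$ on each of $O(n)$ strips, so it tends to zero in $Y^0$.

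Linearizing (5) at the PS gives

$$
L^0+V^0=Te^{-i\Theta}L_Pe^{i\Theta}T^*,\qquad L_Py=iy_t+\tfrac12y_{xx}+(2|P|^2-1)y+P^2\bar y,
$$

where $T^*U=U+iw_0\Pi\operatorname{Im}U$. The equation $T^*U=y$ is equivalent to

$$
U=y-iw_0\phi,\qquad \phi+\Pi(\phi\operatorname{Re}w_0)=\Pi\operatorname{Im}y .
$$

Since $\Pi|w_0|\le\frac14$, it is uniquely solvable among uniformly locally $L^2$ functions. If $\|y\|_{\rm ul}<\infty$, then $U-y\in\mathcal D$.

Put $v=e^{i\Theta}T^*v_\infty$. It suffices to prove $v=0$. Since $\Theta=O(1/r)$, we have shown that

$$
\langle v,L_Py\rangle=0\quad\text{if } y\in\partial_x^3G^0C_c^\infty+\mathcal D\ \text{ and }\ L_Py\in C_c^\infty. \tag{10}
$$

In particular, $L_Pv=0$.

*Step 3: an intertwining identity.* Let $s=4x/F$ and $m=(1+P)/2$. Define

$$
A_1=\kappa^3-2s\kappa^2+(1+s^2-m^2)\kappa+2s(m-1),\qquad A_2=\kappa^2-2s\kappa+s^2+(m-1)^2,
$$

with $\kappa=\frac12\partial_x$. For real $\xi,\eta$ put $\mathcal J(\xi,\eta)=A_1\xi-iA_2\eta$. We claim that

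$$
L_P\mathcal J(\xi,\eta)=i\mathcal J\big(\xi_t-\eta_x,\ \eta_t+\xi_x+\tfrac14\xi_{xxx}\big). \tag{11}
$$

We use two standard facts about the NLS Lax system [17, Sec. 2]. First, a Lax solution $\varphi$ yields the solution $\varphi_1^2-\bar\varphi_2^2$ of the linearized NLS. Second, the Darboux transformation at $\lambda_0=1$, with seed $(1+2x+2it,\,1-2x-2it)$, sends $u=1$ to $u=-P$. It sends a Lax solution with spectral parameter $\lambda$ to

$$
\hat\varphi=\begin{pmatrix}\lambda-s&m\\ \bar m&\lambda+s\end{pmatrix}\varphi .
$$

Treat $\kappa$ temporarily as a number, with $\lambda^2=1+\kappa^2$. At $u=1$ there are Lax solutions proportional to $(1,\kappa-\lambda)e^{\kappa(x+i\lambda t)}$. With $\Psi=\varphi_1\varphi_2$, they satisfy $\varphi_1^2=-(\kappa+\lambda)\Psi$ and $\varphi_2^2=(\kappa-\lambda)\Psi$. Squaring the components of $\hat\varphi$ gives

$$
\hat\varphi_1^2=-(A_1+\lambda A_2)\Psi,\qquad \hat\varphi_2^2=(\bar A_1-\lambda\bar A_2)\Psi,
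$$

where the bars conjugate only the coefficients. Hence $L_P\mathcal J(\xi,\eta)=0$ for $(\xi,\eta)=\operatorname{Re}(\Psi,i\lambda\Psi)$. The right side of (11) also vanishes for these pairs.

The difference of the two sides of (11) is a differential operator in $x$ alone. Take $\kappa=ik/2$ and both signs of $\lambda$. At any fixed time, the pairs above then span all trigonometric pairs of wavenumber $k\ne\pm2$. So the difference is zero, which proves (11).

*Step 4: reduction to ordinary differential equations.* For $f\in C_c^\infty$, write $G^0f=a+ib$ and take $y=\mathcal J(a,-b_x/2)$. Since $s$ and $m-1$ are $O(1/r)$ with all derivatives, $y\in\frac18\partial_x^3G^0f+\mathcal D$. By (11),

$$
L_Py=i\mathcal J(\operatorname{Im}f,\tfrac12\operatorname{Re}f_x)\in C_c^\infty .
$$

Thus (10) gives $\operatorname{Im}(A_1^{\mathsf t}\bar v)=0$ and $\partial_x\operatorname{Re}(A_2^{\mathsf t}\bar v)=0$, where $\mathsf t$ denotes the formal transpose. Test $\operatorname{Re}(A_2^{\mathsf t}\bar v)$ against $n^{-1}\chi(x/n)$ times a test function of $t$, and let $n\to\infty$. The decay of the coefficients shows that $\operatorname{Re}(A_2^{\mathsf t}\bar v)=0$.

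These two equations give smoothness of $v$ in $x$ by iteration, and $L_Pv=0$ then gives smoothness in $t$. At $t=0$ they decouple. With $q=2x$, $F=1+q^2$, $s=2q/F$ and $v=v_1+iv_2$, they read

$$
v_1''+2(sv_1)'+\frac4Fv_1=0,\qquad v_2'''+2(sv_2)''+2(s^2v_2)'+\frac{4s}Fv_2=0,
$$

where primes denote $d/dq$. By symmetry, $v_1$ is even and $v_2$ is odd. Each equation has a one-dimensional space of solutions of that parity. Substitution shows that these spaces are spanned by

$$
1+\frac4F-\frac8{F^2}=P+xP_x,\qquad q\Big(1-\frac4F\Big)=2xP .
$$

These are, up to a factor, the initial values of the scaling and Galilean modes of $L_P$. Consequently, for some real $c_1,c_2$,

$$
v=c_1(P+xP_x+2tP_t+2itP)+c_2(ixP-tP_x).
$$

Here we used uniqueness for $L_Pv=0$ among solutions whose local $L^2$ norms grow polynomially in $x$. It follows by duality, since the inhomogeneous Cauchy problem for the symmetric operator $L_P$ is solvable in the Schwartz class in either time direction.

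The displayed function equals $i(2c_1t+c_2x)+O(1)$. It is uniformly locally $L^2$ only if $c_1=c_2=0$. Hence $v=0$. ∎

### D. Existence

**A compact approximation.** Let $\theta_l(x)=\theta(x-l-\frac12)$ be a smooth partition of unity, with $\theta$ even and compactly supported. Let $\chi_n=\chi(x/n)\chi(t/n)$, and let $J$ be an even mollifier on the scale $1/n$. Write $G_{[l]}=G_+$ for $l\ge0$ and $G_{[l]}=G_-$ for $l<0$. With this choice, a distant source has little effect near $x=0$.

For symmetric $U\in X$, define

$$
f_l=JB^*\big(\theta_l\chi_nW'(BJU)\big),\qquad U_1=-\sum_lG_{[l]}f_l,
$$

$$
d=-(I+VG)^{-1}\big(f_*+JB^*\chi_nM(BJU)+VU_1\big),\qquad \mathcal T_nU=U_1+Gd .
$$

The map $\mathcal T_n$ preserves symmetry. It is continuous and compact, because it depends continuously on the restriction of $BJU$ to a compact set, in the uniform norm. Its fixed points solve (6) with the two nonlinear terms truncated.

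**The a priori estimate.** Suppose $U=\sigma\mathcal T_nU$, with $0\le\sigma\le1$ and $\rho=\|U\|_X\le1$. Absorb $\sigma$ into $f_l$, $U_1$ and $d$. Lemmas 1–3 give

$$
\|U_1^\flat\|_\flat+N_0(U_1^\sharp)\le C\rho^2,\qquad [U_1]_j\le C\langle j\rangle\rho^2 .
$$

Also $[U_1]_j\le\rho+C\|d\|_Y$, since $U_1=U-Gd$. Therefore

$$
\|VU_1\|_Y\le C\sum_j\langle j\rangle^{-3/2}\min\big(\langle j\rangle\rho^2,\ \rho+\|d\|_Y\big)\le C\rho\,(\rho+\|d\|_Y)^{1/2}.
$$

The term containing $M$ has norm at most $C\sum_l\min(\rho^2,\langle l\rangle^{-3/2}\rho)\le C\rho^{4/3}$. Proposition 5 now bounds $d$. With $f=LU=d-\sum_lf_l$, we obtain

$$
\|d\|_Y+\|f\|_*+\|U^\flat\|_\flat+N_0(U^\sharp)\le C(\delta+\rho^{4/3}). \tag{12}
$$

It remains to bound the last term in Lemma 4. Let $\zeta=\zeta_j-\zeta_0$. Clearly $|\langle d,\zeta U_x\rangle|\le C\rho\|d\|_Y$. For the nonlinear sources, translation invariance of $W$ gives the key cancellation:

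$$
\Big\langle\sum_lf_l,\zeta U_x\Big\rangle=-\sigma\iint(\zeta\chi_n)_x\,W(BJU)+\sigma\iint\chi_nW'(BJU)\cdot[JB,\zeta]U_x. \tag{13}
$$

The sum over $l$ of $\sup_{I_l\times\mathbb R}|(\zeta\chi_n)_x|$ is bounded independently of $j$ and $n$. By Lemma 1, the first integral is $O(\rho^3)$.

For the second integral, the kernels of $[J,\zeta]$ and $[\partial_xJ,\zeta]$ have $L^1$ norms bounded by the local supremum of $|\zeta'|$, uniformly in $n$. Moreover,

$$
[\partial_x^2J,\zeta]U_x=[\partial_xJ,\zeta]U_{xx}+J\partial_x(\zeta'U_x),
$$

and the terms containing $\Pi$ have smooth, compactly supported kernels. Thus on strip $l$ the commutator in (13) is at most $C\rho(\mu_0+\mu_j)(l)$, in $L^2$ for its first three components and in $L^\infty$ for the others. By Lemma 1, the second integral is also $O(\rho^3)$.

Lemma 4, (12) and (13) yield

$$
\rho\le C_1(\delta+\rho^{4/3}),
$$

with $C_1$ independent of $n$ and $\sigma$. For small $\delta$ this excludes $\rho=2C_1\delta$. By the Leray–Schauder principle, $\mathcal T_n$ has a fixed point $U^{(n)}$ with $\|U^{(n)}\|_X<2C_1\delta$.

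**Removing the truncation.** By Lemma 2, along a subsequence $w^{(n)}$ converges in $L^q_{\rm loc}$ for $q<10$, and $\nabla\phi^{(n)}$ converges in $C^\infty_{\rm loc}$. The functions $w_1^{(n)},w_2^{(n)}$ converge weakly in $L^2_{\rm loc}$. If $\beta>0$, then $w_1^{(n)}$ converges strongly there, by interpolation. The list of monomials in Lemma 1 shows that every nonlinear term converges in distributions. The limit $U$ solves (6), and $\|U\|_X+\|LU\|_*\le C\delta$.

Let $E$ correspond to $(w_0+w,\Theta+\phi)$. It equals $L(w_0+i\Theta+U)$ plus the local part of $B^*W'(Z_0+BU)$. By (6), it is minus the mollified part, so it is bounded and purely imaginary.

Identity (5) extends to this pair by mollification. Indeed, locally $w\in L^{10}\cap L^2_tH^m_x\cap H^1_tH^{-m}_x$, with $m=1$ if $\beta=0$ and $m=2$ otherwise. Hence

$$
E=-\Pi\big(E\operatorname{Re}(w_0+w)\big),\qquad \|E\|_\infty\le(\tfrac14+C\delta)\|E\|_\infty .
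$$

So $E=0$, and $u=e^{i\phi}P+z$ solves (2), with $z=e^{i(\Theta+\phi)}w$.

Lemma 2 gives part (b) of the Theorem. All derivatives of $\nabla\phi$ have ul-norm $O(\delta)$, which gives the statements about $\phi$ in (a) and (c).

### E. Pointwise bounds

Since $H^{1/2}$ does not embed in $L^\infty$, slightly more regularity is needed. For $0<h\le1$, let $\Delta_hy=y(x+h,t)-y(x,t)$ and $c_j=N_j(\Delta_hw)$. We will use the inequality

$$
\|\Delta_hy\|_{L^2_x}\le h^{1/2}\|y_x\|_{L^1_x}. \tag{14}
$$

**Propagation from $x=0$.** The function $z$ satisfies

$$
(i\partial_t-\Omega(D))z=\tilde f:=-\mathcal F(e^{i\phi}P)-\nabla H(e^{i\phi}P+z)+\nabla H(e^{i\phi}P).
$$

The $x$-derivative of the last two terms together is at most $C\langle z\rangle^4(|z|+|z_x|)$, and $z$ is bounded in $L^\infty_tL^8(I_j)$. The first term is $e^{i\phi}\mathcal F(P)$ plus terms containing derivatives of $\phi$, up to sign. Hence $\tilde f$ is $O(\delta)$ in $L^2_tW^{1,1}(I_j)$, and $\|\Delta_h\tilde f\|_{\rm ul}\le C\delta h^{1/2}$.

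Apply (7) and (8) to $\Delta_hz$, using $\sum_l\sup_{I_l}|\zeta_j-\zeta_0|\le C\langle j\rangle$. This gives

$$
N_j(\Delta_hz)^2\le C_0N_0(\Delta_hz)^2+C\delta^2\langle j\rangle h^{1/2}.
$$

Up to errors $O(\delta h)$, the quantities $N_j(\Delta_hz)$ and $c_j$ are comparable, with constants independent of $R$. Since also $c_j\le C\delta$, and $\min(1,y)\le y^{2/3}$, we obtain

$$
c_j\le C_0c_0+C\delta\langle j\rangle^{1/3}h^{1/6}. \tag{15}
$$

**Regularity at $x=0$.** The limit solution satisfies $U=U^\flat+U^\sharp$, with $\|U^\flat\|_\flat\le C\delta$ and

$$
U^\sharp=\sum_l\big(G^\sharp d_l-G^\sharp_{[l]}f_l\big).
$$

Here $G^\sharp=\frac12(G^\sharp_++G^\sharp_-)$, and

$$
f_l=B^*\theta_lW'(BU),\qquad d_l=-\theta_lf_*-B^*\theta_l\big(W''(Z_0)BU+M(BU)\big).
$$

Indeed, the corresponding series for $U^{(n)}$ converges weakly term by term. By Lemmas 1 and 3, its terms are $O(\delta\langle l\rangle^{-3/2})$ in the norm $N_0$, uniformly in $n$.

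By the proof of Lemma 1, each of $\vec f_l$ and $\vec d_l$ is a combination of $w_1,w_2$ with smooth coefficients, plus a remainder of norm $O(\delta)$ in $L^2_tW^{1,1}_x$. For $f_l$, the coefficients and their derivatives are $O(\delta)$. For $d_l$, they vanish with the derivatives of $\Theta$ and are at most $C_0(R+|l|)^{-2}$. The remainder in $d_l$ is also $O(\delta\langle l\rangle^{-3/2})$ in $L^2$.

Now use (14), Lemma 3(ii) and $\sum_l\min(h^{1/2},\langle l\rangle^{-3/2})\le Ch^{1/6}$. Since $N_0(\Delta_h(w-U^\sharp))\le C\delta h$, we get

$$
c_0\le C\delta h^{1/6}+\sum_l\Big(C\delta\langle l\rangle^{-3/2}+C_0(R+|l|)^{-2}\Big)c_l .
$$

Inserting (15) gives $c_0\le C\delta h^{1/6}+(C\delta+C_0/R)c_0$. For $R$ large and $\delta_0$ small, the last term is absorbed. Consequently

$$
N_j(\Delta_hz)\le C\delta\langle j\rangle^{1/3}h^{1/6}.
$$

**Conclusion.** These difference estimates bound $z$, $z_x$, $\sqrt\beta z_{xx}$ and $\tilde f$ by $C\delta\langle j\rangle^{1/3}$ in $L^2_tH^{1/8}_x$ near $I_j$. By Lemma 2(i), $z$ obeys the same bound in $C_0(\mathbb R;H^{5/8}(I_j))$. In particular, $z$ is continuous and (c) holds.

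Finally, extend $z(\cdot,t)$ from $I_j$ to the line and split its Fourier transform at $|k|=N$, as in [18]. By the Cauchy–Schwarz inequality,

$$
\|z(\cdot,t)\|_{L^\infty(I_j)}\le C\sqrt{\log N}\,\|z(\cdot,t)\|_{H^{1/2}(I_j)}+CN^{-1/8}\|z(\cdot,t)\|_{H^{5/8}(I_j)} .
$$

The choice $N=(2+|j|)^3$ proves (a) and completes the proof of the Theorem. ∎

## References

1. D. H. Peregrine, J. Austral. Math. Soc. B **25**, 16 (1983).
2. B. Kibler et al., Nature Phys. **6**, 790 (2010).
3. A. Chabchoub, N. P. Hoffmann and N. Akhmediev, Phys. Rev. Lett. **106**, 204502 (2011).
4. A. Ankiewicz, N. Devine and N. Akhmediev, Phys. Lett. A **373**, 3997 (2009).
5. C. B. Ward, P. G. Kevrekidis and N. Whitaker, *Evaluating the robustness of rogue waves under perturbations*, arXiv:1712.03292.
6. C. B. Ward, P. G. Kevrekidis, T. P. Horikis and D. J. Frantzeskakis, arXiv:1910.01252.
7. M. Caso-Huerta, L. Bu, S. Chen, S. Trillo and F. Baronio, arXiv:2411.04891.
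8. G. Schneider and N. Thorin, arXiv:2507.01632.
9. J. Henninger, arXiv:2606.07021.
10. C. Muñoz, arXiv:1608.08169.
11. M. D. Groves and G. Schneider, Commun. Math. Phys. **219**, 489 (2001).
12. J. Shatah and C. Zeng, Nonlinearity **16**, 591 (2003).
13. T. Kato, Adv. Math. Suppl. Stud. **8**, 93 (1983).
14. P. Gérard, Contemp. Math. **473**, 129 (2008).
15. D. Bilman and P. D. Miller, arXiv:1710.06568; A. Calini and C. M. Schober, arXiv:1803.06584.
16. Y. Liu and J. Wei, Arch. Ration. Mech. Anal. **234**, 1335 (2019).
17. M. Haragus and D. E. Pelinovsky, J. Nonlinear Sci. **32**, 66 (2022), arXiv:2112.14426.
18. H. Brezis and T. Gallouët, Nonlinear Anal. **4**, 677 (1980).
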